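\documentclass{amsart}
\usepackage{amssymb,esint}
\usepackage[centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A_p}
\newcommand{\V}{\mathcal V_p}
\newcommand{\pw}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks

\begin{document}

\title[Maximal regularity for the $p$-Stokes system]{Maximal Sobolev regularity of the stress and the pressure for the $p$-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-Stokes system governs slow flows of power-law fluids. We prove that its viscous stress and its pressure inherit the local Sobolev regularity of the data. In three dimensions they belong to $W^{1,2}_{\rm loc}$ if and only if the force belongs to $L^2_{\rm loc}$, provided that $\frac{1+\sqrt5}2<p<4$. For every $1<p<2$ and in every dimension we find the exact range of maximal regularity in the natural scale $W^{t,p'}$, namely $0<t<p-\frac1p$. The same results hold for the symmetric gradient $p$-Laplace system.
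\end{abstract}

\maketitle

\section{Introduction and main results}\label{S:intro}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $1<p<\infty$. The $p$-Stokes system reads
\begin{equation}\label{stokes}
-\dv(\A(\E u))+\nabla\Pi=f,\qquad \dv u=0\qquad\text{in $\Omega$.}
\end{equation}
The unknowns are the velocity $u\colon\Omega\to\R^n$ and the pressure $\Pi\colon\Omega\to\R$, and
\[
\E u=\tfrac12\big(\nabla u+(\nabla u)^T\big),\qquad \A(\xi)=|\xi|^{p-2}\xi\quad\text{for $\xi\in\R^{n\times n}$.}
\]
The matrix $\A(\E u)$ is the \emph{viscous stress}. The system \eqref{stokes} is the basic model for shear-thinning ($p<2$) and shear-thickening ($p>2$) fluids, and it also describes incompressible solids with power hardening; see \cite{FS00}. If the constraint and the pressure are dropped, one is left with the symmetric gradient $p$-Laplace system
\begin{equation}\label{laplace}
-\dv(\A(\E u))=f\qquad\text{in $\Omega$.}
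\end{equation}
We treat the two systems together, with the convention that $\Pi=0$ for \eqref{laplace}. A \emph{local weak solution} is a pair $(u,\Pi)\in W^{1,p}_{\rm loc}(\Omega)\times L^{p'}_{\rm loc}(\Omega)$, where $p'=\frac p{p-1}$, which satisfies the system in the sense of distributions.

Our subject is \emph{maximal regularity}: are the stress and the pressure exactly one derivative smoother than $f$? The model statement is
\begin{equation}\label{maxreg}
\A(\E u),\ \Pi\in W^{1,2}_{\rm loc}(\Omega)\qquad\text{if and only if}\qquad f\in L^2_{\rm loc}(\Omega).
\end{equation}

Much is known for the $p$-Laplacian with the full gradient. Cianchi and Maz'ya proved the analogue of \eqref{maxreg} for scalar equations and every $p>1$ in \cite{CM18}, and systems are treated in \cite{CM19,BCDM22}. Scalar equations with data in $L^q$ are the subject of recent work of De Filippis, Kuusi and Mingione \cite{DKM26a,DKM26b}. Fractional differentiability of the flux is established in \cite{AKM18,BDW20}.

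For the symmetric gradient, the problem was taken up by Behn, Cianchi, Diening and Peng \cite{BCDP26}. They proved \eqref{maxreg} for the system \eqref{laplace} in a range of exponents depending on $n$, which is $p>\frac53$ when $n=3$. Iandoli, Sciunzi, Spadaro and Vuono \cite{ISSV26} then obtained a range independent of $n$, approximately $1.776<p<2.405$. Both papers rest on differential identities in which the system is multiplied by a field such as $|\E u|^{p-2}\Delta u$. This field is not solenoidal, and for \eqref{stokes} it produces a pressure term of top order.

The published theory of \eqref{stokes} is accordingly of a different kind. The field $\V(\E u)=|\E u|^{\frac{p-2}2}\E u$ belongs to $W^{1,2}_{\rm loc}$ when the force is regular enough \cite{Nau88,FS00,DK13}. Integrability is transferred from data in divergence form to the stress in \cite{DK13}, and so is Campanato regularity in the plane in \cite{DKS14}. Fractional differentiability of the pressure for $p<2$ is studied in \cite{Cav25}. On the other hand, the property $\Pi\in W^{1,p'}$ is a standard hypothesis in the error analysis of finite element methods, see e.g. \cite{BBDR12}.

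Some restriction is unavoidable when $p<2$. This is shown by the following solenoidal variant of \cite[Example 1.1]{BCDP26}.

\begin{example}\label{ex}
Let $1<p<2$ and $u(x)=(2x_1x_2,-x_1^2-x_2^2,0,\dots,0)$. Then $\dv u=0$ and
\[
\A(\E u)=g\operatorname{diag}(1,-1,0,\dots,0),\qquad\text{where}\quad g(x)=2^{\frac{3p-4}2}|x_2|^{p-2}x_2 .
\]
Hence $(u,-g)$ solves \eqref{stokes} with $f=0$. The field $(2x_1x_2,-x_1^2,0,\dots,0)$ of \cite{BCDP26} solves \eqref{laplace} with $f=0$, and its stress is also $g$ times a constant matrix. For $1<q<\infty$,
\[
g\in W^{t,q}_{\rm loc}(\R^n)\qquad\text{if and only if}\qquad t<p-1+\tfrac1q .
\]
For the natural exponent $q=p'$, this condition reads $t<p-\frac1p$.
\end{example}

Our main result shows that, for $q=p'$, there is no other obstruction. It also covers a range of further exponents $q$, and all $p\geq2$. Set
\begin{equation}\label{tp}
t_p=\min\{p,2\}-\frac1p .
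\end{equation}
We write the force as $f=-\dv F$, and denote by $[\,\cdot\,]_{W^{t,q}}$ the top order seminorm in the Sobolev--Slobodeckij space $W^{t,q}$.

\begin{theorem}\label{T:main}
Let $n\ge2$ and $1<p,q<\infty$. Assume that
\begin{equation}\label{range}
0<t<t_p\qquad\text{and}\qquad 0<t-\frac nq+\frac n{p'}<t_p ,
\end{equation}
and that $q\ge2$ if $t=1$. Let $F\in W^{t,q}_{\rm loc}(\Omega;\R^{n\times n})$, and let $(u,\Pi)$ be a local weak solution to \eqref{stokes} or \eqref{laplace} with $f=-\dv F$. Then
\[
\A(\E u),\ \Pi\in W^{t,q}_{\rm loc}(\Omega).
\]
Moreover, if $B_{2R}\subset\subset\Omega$, then
\begin{equation}\label{mainest}
[\A(\E u)]_{W^{t,q}(B_R)}+[\Pi]_{W^{t,q}(B_R)}\le c\Big([F]_{W^{t,q}(B_{2R})}+R^{\frac nq-n-t}\|\A(\E u)\|_{L^1(B_{2R})}\Big),
\end{equation}
where $c=c(n,p,t,q)$.
\end{theorem}

The converse holds trivially, since $F=\A(\E u)-\Pi I$ is an admissible datum. The lower bound in the second condition of \eqref{range} says that $W^{t,q}$ is locally compactly embedded into $L^{p'}$, and keeps the problem within the framework of weak solutions.

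The case $t=1$, $q=2$ yields \eqref{maxreg}. Note that $t_p>1$ exactly when $p$ exceeds the golden ratio $\frac{1+\sqrt5}2\approx1.618$.

\begin{corollary}[Square integrable forces]\label{C:L2}
Assume that
\begin{equation}\label{L2range}
\max\Big\{\frac{1+\sqrt5}2,\frac{2n}{n+2}\Big\}<p<2+\frac2{n-2},
\end{equation}
where the upper bound is $\infty$ if $n=2$. Then \eqref{maxreg} holds for every local weak solution to \eqref{stokes} or \eqref{laplace}. If $f\in L^2_{\rm loc}(\Omega)$ and $B_{2R}\subset\subset\Omega$, then, with $c=c(n,p)$,
\[
\|\nabla(\A(\E u))\|_{L^2(B_R)}+\|\nabla\Pi\|_{L^2(B_R)}\le c\big(\|f\|_{L^2(B_{2R})}+R^{-\frac n2-1}\|\A(\E u)\|_{L^1(B_{2R})}\big).
\]
\end{corollary}

Thus every $p>\frac{1+\sqrt5}2$ is admissible in the plane, and every $p\in(\frac{1+\sqrt5}2,4)$ in three dimensions. For the system \eqref{laplace}, the lower bound in \eqref{L2range} improves those of \cite{BCDP26,ISSV26} when $3\le n\le 15$. The upper bounds of those papers, and the planar lower bound $\approx1.612$ of \cite{BCDP26}, are not improved.

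In the natural scale $q=p'$ we obtain a complete answer for all shear-thinning exponents.

\begin{corollary}[Sharp range]\label{C:sharp}
Let $n\ge2$, $1<p<2$ and $t>0$, and consider either \eqref{stokes} or \eqref{laplace}.
\begin{enumerate}
\item[(i)] The implication
\[
f=-\dv F,\quad F\in W^{t,p'}_{\rm loc}\quad\Longrightarrow\quad \A(\E u),\ \Pi\in W^{t,p'}_{\rm loc}
\]
holds for all local weak solutions if and only if $t<p-\frac1p$.
\item[(ii)] The implication
\[
f\in L^{p'}_{\rm loc}\quad\Longrightarrow\quad \A(\E u),\ \Pi\in W^{1,p'}_{\rm loc}
\]
holds for all local weak solutions if and only if $p>\frac{1+\sqrt5}2$.
\end{enumerate}
\end{corollary}

In particular, for $p<2$ the golden ratio is the exact threshold for the interior validity of the hypothesis $\Pi\in W^{1,p'}$ mentioned above. The convective term can also be included.

\begin{corollary}[Power-law Navier--Stokes flows]\label{C:NS}
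Let $n=3$, $\frac95<p<4$ and $f\in L^2_{\rm loc}(\Omega)$. Assume that $(u,\Pi)\in W^{1,p}_{\rm loc}(\Omega)\times L^{p'}_{\rm loc}(\Omega)$ satisfies
\[
-\dv(\A(\E u))+\dv(u\otimes u)+\nabla\Pi=f,\qquad\dv u=0\qquad\text{in $\Omega$.}
\]
Then $\A(\E u),\Pi\in W^{1,2}_{\rm loc}(\Omega)$.
\end{corollary}

We do not claim that the range \eqref{L2range} is optimal. Example \ref{ex} rules out \eqref{maxreg} only for $p\le\frac32$. Nor do we settle the question of the $C^{1,\alpha}$ regularity of solutions for $n\ge3$.

The absence of a $C^{1,\alpha}$ theory is, in fact, the main difficulty. Comparison arguments such as those of \cite{BDW20,DKM26b} start from H\"older estimates for the gradient of solutions to the homogeneous problem, which are not at our disposal. Our approach replaces them with two ingredients.

The first is a coercivity inequality for $\int\A(w)\cdot(-\Delta)^{s/2}w\,dx$, valid for arbitrary fields $w$ and for orders $2<s<1+\min\{p,p'\}$. Fourier multipliers preserve solenoidal fields, so that this inequality is compatible with the pressure. For $s\le2$ the positivity of this integral is the classical inequality of Stroock and Varopoulos \cite{Var85}. Counterexamples for operators of higher order are given in \cite{LM99,LS21}. The quantity which we control, $\int|w|^{p-s}|\nabla w|^s\,dx$, is of the type considered by Lions and Villani \cite{LV95}.

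The second is an excess functional which is superlinear in the relative oscillation of $\V(\E u)$. We do not prove that it decays at every point. We show that it decays on average over the subcubes of a cube, and this is all that Sobolev estimates require. The alternative between degenerate and nondegenerate balls used at this stage is classical, see e.g. \cite{DM04}. The idea of transferring Besov regularity to the stress through local oscillations is taken from \cite{BDW20}.

The paper is organized as follows. Section \ref{S:prelim} collects background material. The inequalities of fractional order are proved in Section \ref{S:ineq}, and are applied to systems with a constant right-hand side in Section \ref{S:const}. Section \ref{S:decay} contains the decay estimates. Theorem \ref{T:main} and its corollaries are proved in Section \ref{S:proof}.

\section{Young functions and function spaces}\label{S:prelim}

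The symbols $\lesssim$ and $\eqsim$ stand for one-sided and two-sided bounds up to multiplicative constants. These depend only on $n$ and on the exponents involved, and further dependences are shown by subscripts. We write $g_B=\fint_Bg\,dx$ and $\tau_hg(x)=g(x+h)-g(x)$, and we set
\[
p_*=\min\{p,p'\},\qquad\text{so that}\qquad p't_p=1+p_*.
\]

For $a>0$ and a number or a matrix $\xi$, let $\xi\pw a=|\xi|^{a-1}\xi$. Thus $\A(\xi)=\xi\pw{p-1}$ and $\V(\xi)=\xi\pw{p/2}$. It is well known that
\begin{align}
|\xi\pw a-\zeta\pw a|&\eqsim(|\xi|+|\zeta|)^{a-1}|\xi-\zeta|,\label{power}\\
(\A(\xi)-\A(\zeta))\cdot(\xi-\zeta)&\eqsim|\V(\xi)-\V(\zeta)|^2,\label{monotone}
\end{align}
see e.g. \cite{DE08}. Define the conjugate Young functions
\[
\varphi(\tau)=\int_0^\tau\max\{1,r\}^{p-2}r\,dr,\qquad\widetilde\varphi(\tau)=\int_0^\tau\max\{1,r\}^{p'-2}r\,dr .
\]
Both satisfy the $\Delta_2$-condition. By \eqref{power},
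\begin{equation}\label{shifted}
|\V(\xi)-\V(\zeta)|^2\eqsim\varphi(|\xi-\zeta|)\eqsim\widetilde\varphi(|\A(\xi)-\A(\zeta)|)\qquad\text{if $\tfrac12\le|\zeta|\le2$.}
\end{equation}
On a ball $B$ of radius $r$, the Poincar\'e and Korn inequalities
\begin{equation}\label{korn}
\int_B\varphi(|w-w_B|)\,dx\lesssim\int_B\varphi(r|\nabla w|)\,dx,\qquad
\int_B\varphi(|\nabla w-(\nabla w)_B|)\,dx\lesssim\int_B\varphi(|\E w|)\,dx
\end{equation}
hold for $w\in W^{1,p}(B;\R^n)$. Moreover, if $g\in L^p(B)$ and $g_B=0$, there exists $y\in W^{1,p}_0(B;\R^n)$ with
\begin{equation}\label{bog}
\dv y=g,\qquad\int_B\varphi(|\nabla y|)\,dx\lesssim\int_B\varphi(|g|)\,dx .
\end{equation}
These facts are proved in \cite[Section 6]{DRS10}.

We shall measure smoothness by the distance from affine functions. For $1\le\gamma<\infty$, let
\[
\osc_\gamma(g,B)=\min_{P\text{ affine}}\Big(\fint_B|g-P|^\gamma\,dx\Big)^{1/\gamma}.
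\]
Let $\theta\le\frac1{16}$ be the reciprocal of an integer. Subdivide $Q^0=[-\frac12,\frac12)^n$ into cubes of side $\theta^j$, $j=0,1,\dots$, called the cubes of generation $j$. For such a cube $Q$, let $\ell_Q$ be its side, and let $B_Q$ be the concentric ball of radius $8\sqrt n\,\ell_Q$. The balls of a fixed generation have overlap bounded in terms of $n$, and
\begin{equation}\label{nested}
B_{Q'}\subset\tfrac18B_Q\qquad\text{if $Q'\subsetneq Q$.}
\end{equation}
We denote by ${\rm ch}_k(Q)$ the family of the $\theta^{-kn}$ subcubes of $Q$ of side $\theta^k\ell_Q$. For nonnegative numbers $a=(a_Q)$ indexed by the cubes of all generations, set
\[
\|a\|_{t,q}=\Big(\sum_Q|Q|\,\ell_Q^{-tq}a_Q^q\Big)^{1/q},\qquad
\|a\|_{*,q}=\Big\|\Big(\sum_Q\ell_Q^{-2}a_Q^2\chi_Q\Big)^{1/2}\Big\|_{L^q(\R^n)}.
\]
The next lemma is the discrete form of the characterization of Besov and Sobolev spaces by oscillations; see \cite{Dor85} and \cite[Sections 3.5 and 5.2]{Tri92}. Its constants also depend on $\theta$.

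\begin{lemma}\label{L:osc}
Let $0<t<2$, $1<q<\infty$ and $1\le\gamma<\infty$. Set $B^0=B_{Q^0}$. Given $g\in L^\gamma(B^0)$, let $a_Q=\osc_\gamma(g,B_Q)$. Then
\begin{equation}\label{osclower}
\|g\|_{B^t_{q,q}(B_{1/4})}\lesssim\|g\|_{L^1(B^0)}+\|a\|_{t,q},\qquad
\|g\|_{W^{1,q}(B_{1/4})}\lesssim\|g\|_{L^1(B^0)}+\|a\|_{*,q}.
\end{equation}
Conversely,
\begin{alignat}{2}
\|a\|_{t,q}&\lesssim\|g\|_{B^t_{q,q}(B^0)}&\qquad&\text{if $t-\tfrac nq+\tfrac n\gamma>0$,}\label{oscB}\\
\|a\|_{*,q}&\lesssim\|g\|_{W^{1,q}(B^0)}&&\text{if $\gamma\le2\le q$.}\label{oscW}
\end{alignat}
\end{lemma}

Recall that $W^{t,q}=B^t_{q,q}$ if $t\ne1$, and that $W^{1,q}\subset B^1_{q,q}$ if $q\ge2$. Finally, $H^{s,p}$ denotes the Bessel potential space on $\R^n$, and $\Lambda^s=(-\Delta)^{s/2}$.

\section{Integral inequalities of fractional order}\label{S:ineq}

No equation is involved in this section. We fix an exponent $s$ such that
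\begin{equation}\label{s}
2<s<1+p_*,
\end{equation}
and begin with scalar functions of one variable.

\begin{lemma}[One-dimensional inequality]\label{L:1d}
If $g\in C_c^\infty(\R)$, then
\begin{equation}\label{1d}
\int_{\{g\ne0\}}|g|^{p-s}|g'|^s\,dx\lesssim\int_\R g\pw{p-1}\Lambda^sg\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Set $\nu=s-1$, $\alpha=\nu/p$ and $\beta=\nu/p'$. By \eqref{s},
\[
0<\alpha,\beta<1,\qquad \alpha+\beta=\nu\in(1,2).
\]
Let $U=|g|^p$. Define $\kappa=\frac{U'}{\nu U}=\frac{g'}{\alpha g}$ where $g\neq0$, and $\kappa=0$ elsewhere. The left-hand side of \eqref{1d} equals $\alpha^sL$, where
\[
L=\int_\R U|\kappa|^s\,dx .
\]
This number is finite. Indeed, $p-s+1>0$, and on each component of $\{g\ne0\}$ an integration by parts gives
\[
(p-s+1)\int|g|^{p-s}|g'|^s\,dx=-(s-1)\int g\pw{p-s+1}|g'|^{s-2}g''\,dx .
\]
In the same way, $-\int g\pw{p-1}g''\,dx=\alpha\beta\int U\kappa^2\,dx$.

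By scaling, $\int_0^\infty(h^2\xi^2-|e^{ih\xi}-1|^2)h^{-1-s}\,dh$ is a positive multiple of $|\xi|^s$. Hence, by Plancherel's theorem, the right-hand side of \eqref{1d} is a positive multiple of
\begin{equation}\label{J}
\mathcal J=\int_0^\infty\Big[\alpha\beta h^2\int_\R U\kappa^2\,dx-\mathcal D(g,h)\Big]\frac{dh}{h^{1+s}},\qquad
\mathcal D(g,h)=\int_\R\tau_h(g\pw{p-1})\,\tau_hg\,dx .
\end{equation}
With $g_\pm$ the positive and negative parts of $g$, we have
\begin{equation}\label{split}
\mathcal D(g,h)=\mathcal D(g_+,h)+\mathcal D(g_-,h)+\mathcal C(h),
\end{equation}
where
\[
\mathcal C(h)=\int_{\{g(x)g(x+h)<0\}}\big(U(x)^{\frac1p}U(x+h)^{\frac1{p'}}+U(x)^{\frac1{p'}}U(x+h)^{\frac1p}\big)\,dx .
\]
Let $c_0=\mathrm B(\alpha+1,\beta+1)$, where $\mathrm B$ is the Beta function.

\smallskip\noindent\textbf{Step 1:} \emph{the terms of one sign.}
Let $\mu(\lambda)=\frac{\alpha\beta}\nu(\lambda^{\alpha-1}+\lambda^{\beta-1})$. For $X,Y\ge0$,
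\begin{equation}\label{layer}
(Y^{\frac1p}-X^{\frac1p})(Y^{\frac1{p'}}-X^{\frac1{p'}})=\int_0^1\big[(Y-\lambda^{-\nu}X)_++(X-\lambda^{-\nu}Y)_+\big]\mu(\lambda)\,d\lambda .
\end{equation}
By symmetry and homogeneity it suffices to check this for $Y=1$ and $X=r^\nu$ with $0\le r\le1$. Both sides then equal $(1-r^\alpha)(1-r^\beta)$.

Let $U_\pm=g_\pm^p$, fix $\lambda\in(0,1)$, and set $H=\frac h{1-\lambda}$. For $z\in\R$,
\begin{align*}
U_\pm(z+H)-\lambda^{-\nu}U_\pm(z+\lambda H)&=\int_\lambda^1\frac d{dr}\big(r^{-\nu}U_\pm(z+rH)\big)\,dr\\
&=\nu\int_\lambda^1r^{-\nu}U_\pm(z+rH)\Big(H\kappa(z+rH)-\frac1r\Big)\,dr .
\end{align*}
Take positive parts and integrate in $z$. This gives
\[
\int_\R\big(U_\pm(x+h)-\lambda^{-\nu}U_\pm(x)\big)_+dx\le\int_\R U_\pm\,G_\lambda(h\kappa)\,dx,
\]
where
\[
G_\lambda(\eta)=\nu\int_\lambda^1r^{-\nu}\Big(\frac\eta{1-\lambda}-\frac1r\Big)_+dr .
\]
By reflection, the same bound holds with $x$ and $x+h$ interchanged on the left and with $G_\lambda(-h\kappa)$ on the right. Since $G_\lambda$ vanishes on $(-\infty,0]$, we deduce from \eqref{layer} that
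\begin{equation}\label{samesign}
\mathcal D(g_+,h)+\mathcal D(g_-,h)\le\int_\R U\,G(h|\kappa|)\,dx,\qquad G=\int_0^1G_\lambda\,\mu(\lambda)\,d\lambda .
\end{equation}

We claim that the integral
\[
c_1=\int_0^\infty\big(\alpha\beta\eta^2-G(\eta)\big)\frac{d\eta}{\eta^{1+s}}
\]
converges absolutely, and that
\begin{equation}\label{c1}
c_1=c_0\,\frac{\sin\pi\alpha+\sin\pi\beta}{-\sin\pi\nu}.
\end{equation}
To see this, observe that
\[
\alpha\beta\eta^2=\mu(1)\int_0^\infty\nu(\eta-\varepsilon)_+\,d\varepsilon,\qquad
G_{1-\varepsilon}(\eta)=\frac1\varepsilon\int_{1-\varepsilon}^1r^{-\nu}\,\nu\Big(\eta-\frac\varepsilon r\Big)_+dr .
\]
A direct computation gives the first of the following identities, and the second follows from it:
\[
\int_0^\infty\nu(\eta-\varepsilon)_+\frac{d\eta}{\eta^{1+s}}=\frac{\varepsilon^{-\nu}}s\quad(\varepsilon>0),\qquad
\int_0^\infty G_{1-\varepsilon}(\eta)\frac{d\eta}{\eta^{1+s}}=\frac{\varepsilon^{-\nu}}s\quad(0<\varepsilon<1).
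\]
Furthermore, if $\varepsilon\le\frac12$, then
\[
\big|\mu(1)\,\nu(\eta-\varepsilon)_+-\mu(1-\varepsilon)G_{1-\varepsilon}(\eta)\big|\lesssim\varepsilon\eta\,\chi_{\{\eta>\varepsilon\}} .
\]
The integral of the right-hand side against $\eta^{-1-s}d\eta$ is a multiple of $\varepsilon^{1-\nu}$, which is integrable near $0$. Thus Fubini's theorem applies, and
\[
c_1=\frac1s\int_0^\infty\big(\mu(1)-\mu(1-\varepsilon)\chi_{(0,1)}(\varepsilon)\big)\varepsilon^{-\nu}\,d\varepsilon
=-\frac{\alpha\beta}{\nu s}\big(\mathrm B(\alpha,1-\nu)+\mathrm B(\beta,1-\nu)\big).
\]
Here we used the formula $\mathrm B(\alpha,z)=\frac1z+\int_0^1((1-\varepsilon)^{\alpha-1}-1)\varepsilon^{z-1}d\varepsilon$ for the continuation of $\mathrm B$ to $-1<z<0$. By the reflection formula, $\mathrm B(\alpha,1-\nu)=\mathrm B(\alpha,\beta)\frac{\sin\pi\beta}{\sin\pi\nu}$, and likewise with $\alpha$ and $\beta$ interchanged. Since $\frac{\alpha\beta}{\nu s}\mathrm B(\alpha,\beta)=c_0$, the identity \eqref{c1} follows.

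\smallskip\noindent\textbf{Step 2:} \emph{changes of sign.}
If $g(x)\ne0$, let $d_-(x)$ and $d_+(x)$ be the distances from $x$ to the nearest zero of $g$ on the left and on the right. Suppose that $x<y$ and $g(x)g(y)<0$. Then $d_+(x)+d_-(y)\le y-x$. Since $\beta/p=\alpha/p'$, Young's inequality gives
\begin{align*}
U(x)^{\frac1p}U(y)^{\frac1{p'}}&\le\frac{U(x)}p\Big(\frac{d_-(y)}{d_+(x)}\Big)^\beta+\frac{U(y)}{p'}\Big(\frac{d_+(x)}{d_-(y)}\Big)^\alpha\\
&\le\frac{U(x)}p\Big(\frac{y-x}{d_+(x)}-1\Big)_+^\beta+\frac{U(y)}{p'}\Big(\frac{y-x}{d_-(y)}-1\Big)_+^\alpha .
\end{align*}
The same holds with $(p,\alpha)$ and $(p',\beta)$ interchanged. For $d>0$ and $a\in\{\alpha,\beta\}$,
\[
\int_0^\infty\Big(\frac hd-1\Big)_+^a\frac{dh}{h^{1+s}}=\mathrm B(a+1,s-a)\,d^{-s}=c_0d^{-s}.
\]
Consequently,
\[
\int_0^\infty\mathcal C(h)\frac{dh}{h^{1+s}}\le c_0\int_{\{g\ne0\}}U\,(d_-^{-s}+d_+^{-s})\,dx .
\]
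On a component $(x_1,x_2)$ of $\{g\ne0\}$, the function $Z=U^{1/s}$ satisfies $Z'=\frac\nu sZ\kappa$ and $Z(x)\le\int_{x_1}^x(Z')_+$. Hardy's inequality, whose constant is $(s/\nu)^s$, yields
\[
\int_{x_1}^{x_2}Ud_-^{-s}\,dx\le\int_{x_1}^{x_2}U\kappa_+^s\,dx .
\]
By reflection, the same holds for $d_+$ and $\kappa_-$. Hence
\begin{equation}\label{cross}
\int_0^\infty\mathcal C(h)\frac{dh}{h^{1+s}}\le c_0L .
\end{equation}

\smallskip\noindent\textbf{Step 3:} \emph{conclusion.}
Combine \eqref{J}, \eqref{split}, \eqref{samesign} and \eqref{cross}, and substitute $\eta=h|\kappa(x)|$. We obtain $\mathcal J\ge(c_1-c_0)L$. By \eqref{c1},
\[
c_1-c_0=c_0\,\frac{(1+\cos\pi\beta)\sin\pi\alpha+(1+\cos\pi\alpha)\sin\pi\beta}{-\sin\pi\nu},
\]
which is positive because $0<\alpha,\beta<1<\nu<2$.
\end{proof}

We need the inequality for matrix fields which are only known to be in $L^p$. For $\varepsilon>0$ let $J_\varepsilon=(1+\varepsilon\Lambda^s)^{-1}$. By Mikhlin's theorem, $J_\varepsilon$ maps $L^p(\R^n)$ into $H^{s,p}$ and is bounded on $L^p(\R^n)$ uniformly in $\varepsilon$. By density, $J_\varepsilon w\to w$ in $L^p(\R^n)$ as $\varepsilon\to0$.

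\begin{lemma}[Inequality for matrix fields]\label{L:nd}
Let $w\in L^p(\R^n;\R^{n\times n})$. Then
\begin{equation}\label{nd}
\int_{\R^n}\big|\nabla\big(w\pw{p/s}\big)\big|^s\,dx\lesssim\liminf_{\varepsilon\to0}\int_{\R^n}\A(w)\cdot\Lambda^sJ_\varepsilon w\,dx .
\end{equation}
In particular, $w\pw{p/s}\in W^{1,s}(\R^n)$ if the right-hand side is finite.
\end{lemma}

\begin{proof}
Assume first that $w\in C_c^\infty$. Let $\Sigma$ be the unit sphere of $\R^{n\times n}$. By homogeneity and rotation invariance, there are constants $c,c'>0$ such that
\[
\A(\xi)=c\int_\Sigma(\xi\cdot\vartheta)\pw{p-1}\vartheta\,d\vartheta\quad(\xi\in\R^{n\times n}),\qquad
|y|^s=c'\int_{\mathbb S^{n-1}}|y\cdot\omega|^s\,d\omega\quad(y\in\R^n).
\]
Apply Lemma \ref{L:1d} to $w\cdot\vartheta$ on every line parallel to $\omega$, and integrate over the lines, over $\omega$ and over $\vartheta$. We obtain
\[
\int_{\R^n}\A(w)\cdot\Lambda^sw\,dx\gtrsim\int_{\{w\ne0\}}\int_{\mathbb S^{n-1}}\int_\Sigma|w\cdot\vartheta|^{p-s}|\partial_\omega w\cdot\vartheta|^s\,d\vartheta\,d\omega\,dx .
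\]
The function $(\xi,\zeta)\mapsto\int_\Sigma|\xi\cdot\vartheta|^{p-s}|\zeta\cdot\vartheta|^sd\vartheta$ is positive and lower semicontinuous on $\Sigma\times\Sigma$. The right-hand side therefore controls $\int_{\{w\ne0\}}|w|^{p-s}|\nabla w|^s\,dx$. Since $w\pw{p/s}$ is continuous, and smooth outside its zero set, it belongs to $W^{1,s}(\R^n)$, and
\begin{equation}\label{ndsmooth}
\int_{\R^n}\big|\nabla\big(w\pw{p/s}\big)\big|^s\,dx\lesssim\int_{\R^n}\A(w)\cdot\Lambda^sw\,dx .
\end{equation}
The left-hand side is lower semicontinuous under convergence of $w$ in $L^p$, and the right-hand side is continuous on $H^{s,p}$. Hence \eqref{ndsmooth} holds for all $w\in H^{s,p}$.

Now let $w\in L^p$ and $w_\varepsilon=J_\varepsilon w$. Then $\Lambda^sw_\varepsilon=(w-w_\varepsilon)/\varepsilon$, and the monotonicity of $\A$ gives
\[
\A(w_\varepsilon)\cdot\Lambda^sw_\varepsilon\le\A(w)\cdot\Lambda^sw_\varepsilon .
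\]
The inequality \eqref{nd} follows on applying \eqref{ndsmooth} to $w_\varepsilon$ and letting $\varepsilon\to0$.
\end{proof}

\section{Systems with a constant right-hand side}\label{S:const}

Solutions with a constant force will serve as comparison maps. The following estimate takes the place of a $C^{1,\alpha}$ bound for them.

\begin{proposition}\label{P:const}
Let $s$ satisfy \eqref{s}. Let $(v,\Pi)\in W^{1,p}(B_1)\times L^{p'}(B_1)$ solve \eqref{stokes} or \eqref{laplace} in $B_1$, with $f$ constant. Then $(\E v)\pw{p/s}\in W^{1,s}(B_{1/4})$, and
\[
\int_{B_{1/4}}\big|\nabla\big((\E v)\pw{p/s}\big)\big|^s\,dx\lesssim\int_{B_1}|\E v|^p\,dx .
\]
\end{proposition}

\begin{proof}
By homogeneity, let $\|\E v\|_{L^p(B_1)}=1$. After subtracting a rigid motion, Korn's inequality gives $\|v\|_{W^{1,p}(B_1)}\lesssim1$. In the case of \eqref{laplace}, testing with a fixed bump function shows that $|f|\lesssim1$. In the case of \eqref{stokes}, we subtract an affine function from $\Pi$ so that $f=0$ and $\Pi_{B_1}=0$, whence $\|\Pi\|_{L^{p'}(B_1)}\lesssim1$. In both cases $S=\A(\E v)-\Pi I$ is symmetric, and
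\[
\dv S=-f,\qquad\|S\|_{L^{p'}(B_1)}+|f|\lesssim1 .
\]

\smallskip\noindent\textbf{Step 1:} \emph{difference quotients.}
This step is classical. Let $\eta\in C_c^\infty(B_{3/4})$, with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$, and let $|h|\le\frac1{16}$. Then
\begin{equation}\label{kornnecas}
\|\nabla(\eta\tau_hv)\|_{L^p}\lesssim\|\eta\tau_h\E v\|_{L^p}+|h|,\qquad
\|\eta\tau_hS\|_{L^{p'}}\lesssim\|\eta\tau_h\A(\E v)\|_{L^{p'}}+|h| .
\end{equation}
The first bound is Korn's inequality. For the second, write
\[
\nabla(\eta\tau_h\Pi)=\dv(\eta\tau_h\A(\E v))-(\tau_hS)\nabla\eta .
\]
The functions $(\tau_hS)\nabla\eta$ and $\eta\tau_h\Pi$ have norm $\lesssim|h|$ in $H^{-1,p'}$, and it remains to use the inequality $\|g\|_{L^{p'}}\lesssim\|\nabla g\|_{H^{-1,p'}}+\|g\|_{H^{-1,p'}}$.

Let $X=\int\eta^2|\tau_h\V(\E v)|^2dx$. Test the equation $\dv\tau_hS=0$ with $\eta^2\tau_hv$. By \eqref{monotone},
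\[
X\lesssim\Big|\int\tau_hS\cdot(\eta\tau_hv\otimes\nabla\eta)\,dx\Big|\lesssim|h|\min\big\{\|\nabla(\eta\tau_hv)\|_{L^p},\ \|\eta\tau_hS\|_{L^{p'}}\big\},
\]
where the first term in the minimum is obtained by moving $\tau_h$ from $S$ to the other factor. Set $a_1=\min\{1,2/p'\}$ and $a_2=\min\{1,2/p\}$. By \eqref{power} and H\"older's inequality,
\[
\|\eta\tau_h\A(\E v)\|_{L^{p'}}\lesssim X^{a_1/2},\qquad\|\eta\tau_h\E v\|_{L^p}\lesssim X^{a_2/2}.
\]
One of the numbers $a_1,a_2$ equals $1$. Hence $X\lesssim|h|(X^{1/2}+|h|)$, that is, $X\lesssim|h|^2$. By \eqref{kornnecas},
\begin{equation}\label{nikolskii}
\|\tau_hS\|_{L^{p'}(B_{1/2})}\lesssim|h|^{a_1},\qquad\|\tau_h\nabla v\|_{L^p(B_{1/2})}\lesssim|h|^{a_2}.
\end{equation}
Since $1<p_*\le2$, we have $a_1+a_2=3-\frac2{p_*}\ge p_*>s-1$. We can thus fix $a\in(0,a_1)$ with $s-a<1+a_2$. By \eqref{nikolskii} and the embedding of Nikolskii spaces into Bessel potential spaces of lower order,
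\begin{equation}\label{bessel}
\|\phi S\|_{H^{a,p'}}+\|\phi v\|_{H^{s-a,p}}\le c_\phi\qquad\text{for every $\phi\in C_c^\infty(B_{1/2})$.}
\end{equation}

\smallskip\noindent\textbf{Step 2:} \emph{use of Lemma \ref{L:nd}.}
Let $\zeta(x)=\exp(-\frac1{1-9|x|^2})$ for $|x|<\frac13$, and $\zeta=0$ elsewhere. All positive powers of $\zeta$ are smooth. Set
\[
w=\zeta\,\E v,\qquad T=\zeta^{p-1}S,\qquad K_\varepsilon=\Lambda^sJ_\varepsilon .
\]
We have $\A(w)=T+\zeta^{p-1}\Pi I$. Either $\Pi=0$, or $w$ and $K_\varepsilon w$ are trace-free. Since $T$ is symmetric and $K_\varepsilon$ commutes with derivatives,
\begin{align*}
\int\A(w)\cdot K_\varepsilon w\,dx&=\int T\cdot K_\varepsilon\big(\nabla(\zeta v)-v\otimes\nabla\zeta\big)\,dx\\
&=\int\big(\zeta^{p-1}f-S\nabla(\zeta^{p-1})\big)\cdot K_\varepsilon(\zeta v)\,dx-\int T\cdot K_\varepsilon(v\otimes\nabla\zeta)\,dx .
\end{align*}
Uniformly in $\varepsilon$,
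\[
\Big|\int g_1K_\varepsilon g_2\,dx\Big|=\Big|\int\Lambda^ag_1\,J_\varepsilon\Lambda^{s-a}g_2\,dx\Big|\lesssim\|g_1\|_{H^{a,p'}}\|g_2\|_{H^{s-a,p}} .
\]
By \eqref{bessel}, the right-hand side of \eqref{nd} is therefore bounded by a constant. The conclusion follows, because $\zeta$ is smooth and positive on $\overline{B_{1/4}}$.
\end{proof}

\section{Decay estimates}\label{S:decay}

In this section $(u,\Pi)$ is a local weak solution to \eqref{stokes} or \eqref{laplace}, with $f=-\dv F$ and $F\in L^{p'}_{\rm loc}(\Omega)$. All balls are compactly contained in $\Omega$. We abbreviate
\[
\sigma=\A(\E u),\qquad V=\V(\E u),
\]
so that $|\sigma|^{p'}=|V|^2$. Let $m=1+1/\min\{2,p'\}$. Then
\begin{equation}\label{m}
1<m<2,\qquad m\ge t_p,\qquad m\min\{2,p'\}>2 .
\end{equation}
Fix $\gamma=\gamma(p)$ such that
\begin{equation}\label{gamma}
1<\gamma<\min\{p_*,2/m\}.
\end{equation}
For a ball $B$, define
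\[
M(B)=\Big(\fint_B|\sigma|^{p'}dx\Big)^{\frac1{p'}},\qquad
e(B)=\frac{\|V-V_B\|_{L^2(B)}}{\|V\|_{L^2(B)}},\qquad
N(B)=M(B)\,e(B)^m,
\]
with $e(B)=0$ if $M(B)=0$. Note that $0\le e(B)\le1$. The quantity $N$ is the excess functional mentioned in Section \ref{S:intro}. We also set
\[
A(B)=\Big(\fint_B|\sigma|^\gamma dx\Big)^{\frac1\gamma}\le M(B),\qquad\Phi(B)=\osc_{p'}(F,B).
\]
The first lemma shows that $\sigma$ behaves as in a linear problem, up to an error which is superlinear in $e$.

\begin{lemma}[Linearization]\label{L:lin}
Let $B'\subset\frac18B$ be balls, and let $\theta$ be the ratio of their radii. Then
\begin{equation}\label{lin}
\osc_\gamma(\sigma,B')\le C_1\theta^2\osc_\gamma(\sigma,B)+c_\theta\big(\osc_\gamma(F,B)+A(B)\,e(B)^{2/\gamma}\big),
\end{equation}
where $C_1=C_1(n,p)$.
\end{lemma}

\begin{proof}
Write $e=e(B)$. The inequality is trivial if $e>\frac12$ or $M(B)=0$. Otherwise, by scaling and homogeneity, we may assume that $B=B_1$ and that $\xi_0=V_B$ has norm $1$. Then $1\le\fint_B|V|\,dx$ and $\fint_B|V|^2dx\le\frac43$. Hence $|V|\ge\frac12$ on a fixed fraction of $B$, and $A(B)\eqsim M(B)\eqsim1$. The matrix $\xi_0$ is symmetric, it is trace-free in the case of \eqref{stokes}, and $\A(\xi_0)=\V(\xi_0)=\xi_0$. Set
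\[
\mathbb A=D\A(\xi_0)={\rm Id}+(p-2)\,\xi_0\otimes\xi_0,\qquad \mathcal R=\sigma-\xi_0-\mathbb A(\E u-\xi_0).
\]
Then $|\mathcal R|^\gamma\lesssim|V-\xi_0|^2$. Where $|\E u-\xi_0|\le\frac12$, this follows from Taylor's formula. Elsewhere, $|\mathcal R|^\gamma\lesssim1+|\E u|^p+|\sigma|^{p'}\lesssim|V-\xi_0|^2$, since $\gamma\le p_*$. Thus $\|\mathcal R\|_{L^\gamma(B)}\lesssim e^{2/\gamma}$.

Let $P$ be an affine matrix field. Solve
\[
\dv(\mathbb A\E w)-\nabla\varpi=\dv\big(\chi_B(F-P-\mathcal R)\big),\qquad\dv w=0\qquad\text{in $\R^n$}
\]
by the Fourier transform, with $w_B=0$. In the case of \eqref{laplace} the constraint is omitted and $\varpi=0$. The eigenvalues of $\mathbb A$ are $1$ and $p-1$, so the system is elliptic uniformly in $\xi_0$. By Mikhlin's theorem,
\begin{equation}\label{w}
\|w\|_{W^{1,\gamma}(B)}+\|\mathcal R\|_{L^\gamma(B)}\lesssim\|F-P\|_{L^\gamma(B)}+e^{2/\gamma}.
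\end{equation}
The function $z=u-\xi_0x-w$ satisfies
\begin{equation}\label{z}
\dv(\mathbb A\E z)-\nabla(\Pi-\varpi)=\dv P\qquad\text{in $B$,}
\end{equation}
and $\dv z=0$ in the case of \eqref{stokes}. As $\dv P$ is constant, the derivatives of $z$ solve the homogeneous linear system. Hence every entry of $\E z$ is annihilated by the determinant of that system. This is a homogeneous elliptic operator with constant coefficients, of order $2n-2$ or $2n$, and it also annihilates affine functions. Interior estimates for it yield
\begin{equation}\label{interior}
\|\E z\|_{C^1(B_{1/2})}\lesssim\|\E z\|_{L^1(B)},\qquad\|\nabla^2\E z\|_{L^\infty(B_{1/2})}\lesssim\osc_\gamma(\mathbb A\E z,B).
\end{equation}
Now choose $P$ to attain $\osc_\gamma(F,B)$. Since
\[
\sigma=\xi_0+\mathbb A\E z+(\mathbb A\E w+\mathcal R),
\]
the inequality \eqref{lin} follows from \eqref{w}, the second bound in \eqref{interior}, and Taylor's formula for $\E z$ on $B'$.
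\end{proof}

The remaining task is to estimate $N$. We consider first the balls on which $e$ is small.

\begin{lemma}[Nondegenerate balls]\label{L:nondeg}
There exists $C_2=C_2(n,p)$, and for every $\theta\in(0,\frac18]$ there exists $\varepsilon_\theta>0$, with the following property. Let $B'\subset\frac18B$ be balls whose radii have ratio $\theta$, and let $e(B)\le\varepsilon_\theta$. Then
\begin{equation}\label{crude}
\tfrac12M(B)\le M(B')\le2M(B),\qquad e(B')\le c_\theta\,e(B).
\end{equation}
If, in addition, $\Phi(B)\le N(B)$, then
\begin{equation}\label{edecay}
e(B')\le C_2\theta\,e(B).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $0<e=e(B)\le\frac12$, and we keep the normalization and the notation of the previous proof. Since $\fint_{B'}|V-\xi_0|^2dx\lesssim\theta^{-n}e^2$, the bounds \eqref{crude} hold for small $e$.

Assume that $\Phi(B)\le N(B)$, and choose $P$ to attain $\Phi(B)$. Then $\|F-P\|_{L^{p'}(B)}\lesssim e^m$. By \eqref{gamma} and \eqref{w},
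\begin{equation}\label{wsmall}
\|w\|_{W^{1,\gamma}(B)}\lesssim e^m .
\end{equation}
By \eqref{shifted} and Jensen's inequality, $\|\E u-\xi_0\|_{L^1(B)}\lesssim e$. Hence \eqref{interior} gives $\|\E z\|_{C^1(B_{1/2})}\lesssim e$. Set $\xi=\xi_0+\E z$, so that $\E u=\xi+\E w$. For small $e$ we have $\frac12\le|\xi|\le2$ in $B_{1/2}$. Since $z$ is smooth, $w\in W^{1,p}(B_{1/2})$. By \eqref{shifted}, \eqref{korn} and \eqref{wsmall},
\begin{equation}\label{bigO}
\int_{B_{1/2}}\varphi(|\nabla w|)+\widetilde\varphi(|\sigma-\A(\xi)|)\,dx\lesssim\int_{B_{1/2}}|V-\V(\xi)|^2dx+e^{2m}\lesssim e^2 .
\end{equation}
Below, $o(e^2)$ refers to the limit $e\to0$, with a rate depending only on $n$ and $p$. Cover $B_{3/8}$ by balls of radius $\varrho=e^{\frac{m-1}{2n}}$ which lie in $B_{1/2}$ and have bounded overlap. The Poincar\'e inequality in \eqref{korn}, together with \eqref{wsmall} and \eqref{bigO}, yields
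\begin{equation}\label{smallo}
\int_{B_{3/8}}\varphi(|w|)\,dx\lesssim\varrho\,e^2+\varphi(\varrho^{-n}e^m)=o(e^2).
\end{equation}
Next, $\A(\xi)=\xi_0+\mathbb A\E z+\mathcal R'$, where $|\mathcal R'|\lesssim e^2$ in $B_{1/2}$. By \eqref{z},
\begin{equation}\label{difference}
\dv(\sigma-\A(\xi))-\nabla\varpi=\dv G\quad\text{in $B_{1/2}$,}\qquad\text{where}\quad G=F-P-\mathcal R'.
\end{equation}
We have $\|G\|_{L^{p'}(B_{1/2})}\lesssim e^m$, and thus, by \eqref{m},
\begin{equation}\label{G}
\int_{B_{1/2}}\widetilde\varphi(|G|)\,dx\lesssim e^{m\min\{2,p'\}}=o(e^2).
\end{equation}

Let $\eta\in C_c^\infty(B_{3/8})$, with $0\le\eta\le1$ and $\eta=1$ on $B_{1/8}$. Test \eqref{difference} with $\eta w-y$. Here $y=0$ in the case of \eqref{laplace}. In the case of \eqref{stokes}, $y$ is given by \eqref{bog} on $B_{3/8}$ for $g=\dv(\eta w)=\nabla\eta\cdot w$, so that the test function is solenoidal. Its gradient is $\eta\nabla w+Y$, where $Y=w\otimes\nabla\eta-\nabla y$ and $\int\varphi(|Y|)\,dx=o(e^2)$ by \eqref{smallo}. We obtain
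\[
\int\eta\,(\sigma-\A(\xi))\cdot\E w\,dx=-\int(\sigma-\A(\xi))\cdot Y\,dx+\int G\cdot(\eta\nabla w+Y)\,dx .
\]
By Young's inequality, \eqref{bigO} and \eqref{G}, the right-hand side is at most $c\lambda e^2+c_\lambda o(e^2)$ for every $\lambda>0$. Hence, by \eqref{monotone},
\[
\int_{B_{1/8}}|V-\V(\xi)|^2dx=o(e^2).
\]
Since $|\nabla(\V(\xi))|\lesssim e$, we conclude that
\[
\fint_{B'}|V-V_{B'}|^2dx\lesssim\theta^2e^2+\theta^{-n}o(e^2).
\]
This gives \eqref{edecay} if $\varepsilon_\theta$ is small enough.
\end{proof}

From now on we use the cubes of Section \ref{S:prelim}, assume that $B^0\subset\subset\Omega$, and write $M_Q=M(B_Q)$, $N_Q=N(B_Q)$, and so on. When $e_Q$ is not small, Proposition \ref{P:const} provides decay on average.

\begin{lemma}[Decay on average]\label{L:deg}
Let $s$ satisfy \eqref{s}. There exists $C_3=C_3(n,p,s)$, and for every $\theta$ and every $k\ge1$ there exists $\delta>0$, such that $\Phi_Q\le\delta M_Q$ implies
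\begin{equation}\label{deg}
\Big(\theta^{kn}\sum_{Q'\in{\rm ch}_k(Q)}N_{Q'}^{p'}\Big)^{1/p'}\le C_3\,\theta^{ks/p'}M_Q .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $B_Q=B_1$, $M_Q=1$ and $\delta\le1$. Let $P$ attain $\Phi_Q$. Let $v\in u+W^{1,p}_0(B_1)$ solve the same system as $u$, with the constant force $-\dv P$. Such a solution exists by the direct method. Testing both systems with $u-v$, and using \eqref{monotone} and Korn's inequality, we find that $X=\|V-\V(\E v)\|_{L^2(B_1)}$ satisfies
\[
X^2\lesssim\int_{B_1}(F-P)\cdot\nabla(u-v)\,dx\lesssim\delta\,(1+X)^{2/p}.
\]
Hence $X^2\lesssim\delta$.

Denote by $\bar M,\bar e,\bar N$ the quantities $M,e,N$ associated with $v$. Set $W=(\E v)\pw{p/s}$, so that $\V(\E v)=W\pw{s/2}$ and $\bar M(B')^{p'}=\fint_{B'}|W|^sdx$. Let $B'=B_{Q'}$ with $Q'\in{\rm ch}_k(Q)$. By \eqref{power} and H\"older's inequality,
\[
\bar M(B')^{p'}\bar e(B')^2\le\fint_{B'}\big|W\pw{s/2}-(W_{B'})\pw{s/2}\big|^2dx
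\lesssim\bar M(B')^{p'(1-\frac2s)}\Big(\fint_{B'}|W-W_{B'}|^sdx\Big)^{\frac2s}.
\]
Since $mp'\ge p't_p>s$ and $\bar e\le1$, the Poincar\'e inequality gives
\[
\bar N(B')^{p'}\le\bar M(B')^{p'}\bar e(B')^s\lesssim\theta^{ks}\fint_{B'}|\nabla W|^sdx .
\]
The balls $B'$ have bounded overlap, and lie in $B_{1/8}$ by \eqref{nested}. Summing over them and using Proposition \ref{P:const}, we obtain \eqref{deg} with $\bar N$ in place of $N$.

Finally, $N(B')$ is a function of $V$ which is uniformly continuous on bounded subsets of $L^2(B')$. Since $X^2\lesssim\delta$, we have $N(B')\le\bar N(B')+\theta^{ks/p'}$ if $\delta$ is small in terms of $\theta$ and $k$.
\end{proof}

The last two lemmas combine into a single inequality which needs no smallness assumption.

\begin{proposition}\label{P:decay}
Let $t$ and $q$ satisfy \eqref{range}. There exist $\theta$, $k$ and $c$, depending only on $n,p,t,q$, such that $C_1\theta^2\le\frac12\theta^t$ and
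\begin{equation}\label{decay}
\Big(\theta^{kn}\sum_{Q'\in{\rm ch}_k(Q)}N_{Q'}^q\Big)^{1/q}\le\tfrac12\theta^{kt}N_Q+c\,\Phi_Q\qquad\text{for every cube $Q$.}
\end{equation}
\end{proposition}

\begin{proof}
Since $t<m<2$, we can fix $\theta\le\frac1{16}$, the reciprocal of an integer, such that
\[
C_1\theta^2\le\tfrac12\theta^t,\qquad C_2\theta\le1,\qquad2(C_2\theta)^m\le\tfrac12\theta^t .
\]
Let $\varepsilon=\varepsilon_\theta$. By \eqref{range}, there exists $s$ satisfying \eqref{s} and
\[
\bar t:=\frac s{p'}-n\Big(\frac1{p'}-\frac1q\Big)_+>t .
\]
Fix $k\ge1$ such that $C_3\varepsilon^{-m}\theta^{k\bar t}\le\frac12\theta^{kt}$. Last, let $\delta>0$ be small in terms of all these parameters.

If $\Phi_Q\ge\delta M_Q$, then \eqref{decay} holds because $N_{Q'}\le M_{Q'}\le\theta^{-kn/p'}M_Q$. We may therefore assume that $\Phi_Q<\delta M_Q$.

Suppose that $e_Q>\varepsilon$. Then $M_Q\le\varepsilon^{-m}N_Q$. Apply Lemma \ref{L:deg}, followed by H\"older's inequality if $q\le p'$, and by the inclusion $\ell^{p'}\subset\ell^q$ if $q>p'$. The left-hand side of \eqref{decay} is then at most $C_3\theta^{k\bar t}M_Q\le\frac12\theta^{kt}N_Q$.

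Suppose that $e_Q\le\varepsilon$. Given $Q'\in{\rm ch}_k(Q)$, let $Q=Q_0\supset Q_1\supset\dots\supset Q_k=Q'$ be the chain of intermediate cubes, and use the index $j$ for $Q_j$. In what follows, $c$ does not depend on $\delta$. Note that $\Phi_j\le c\,\Phi_0$. We show by induction on $j\le k$ that
\[
e_j\le\varepsilon,\qquad M_j\ge2^{-j}M_0,\qquad N_j\le(\tfrac12\theta^t)^jN_0+c\,\Phi_0 .
\]
Assume these bounds for some $j<k$. The bound for $M_{j+1}$ follows from \eqref{crude}. If $\Phi_j\le N_j$, then Lemma \ref{L:nondeg} gives $e_{j+1}\le e_j$ and $N_{j+1}\le\frac12\theta^tN_j$. If $\Phi_j>N_j$, then $e_j^m<\Phi_j/M_j\le c\delta$. In this case \eqref{crude} gives $e_{j+1}\le c\,\delta^{1/m}\le\varepsilon$ and $N_{j+1}\le cN_j\le c\,\Phi_0$. The induction is complete, and the case $j=k$ implies \eqref{decay}.
\end{proof}

\section{Proof of Theorem \ref{T:main} and of its corollaries}\label{S:proof}

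\begin{proof}[Proof of Theorem \ref{T:main}]
We keep the notation of Section \ref{S:decay}, with $\theta$ and $k$ as in Proposition \ref{P:decay}. By \eqref{range}, $F\in L^{p'}_{\rm loc}(\Omega)$. In Steps 1--3 we assume that $3B^0\subset\subset\Omega$, and we set
\[
K=[F]_{W^{t,q}(3B^0)}+\|\sigma\|_{L^{p'}(3B^0)}.
\]
There is a polynomial $P$ of degree less than $t$ such that $\|F-P\|_{W^{t,q}(3B^0)}\lesssim K$. Subtracting $P$ does not change the oscillations of $F$.

\medskip\noindent\textbf{Step 1:} \emph{the Besov estimate.}
Our assumptions ensure that $W^{t,q}\subset B^t_{q,q}$. By \eqref{range} and \eqref{oscB}, $\|\Phi\|_{t,q}\lesssim K$. Let $S_j$ and $T_j$ be the norms $\|\cdot\|_{t,q}$ of $N$ and $\Phi$ restricted to the cubes of generation $j$. By \eqref{decay} and Minkowski's inequality,
\[
S_{j+k}\le\tfrac12S_j+cT_j\qquad\text{for $j\ge0$.}
\]
Moreover, $S_j\lesssim M(B^0)$ for $j<k$. Therefore
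\begin{equation}\label{Nbound}
\|N\|_{t,q}\lesssim K .
\end{equation}
Set $D_Q=\osc_\gamma(\sigma,B_Q)$, $\Psi_Q=\osc_\gamma(F,B_Q)$ and $Z_Q=A_Qe_Q^{2/\gamma}$. By Lemma \ref{L:lin},
\[
\ell_{Q'}^{-t}D_{Q'}\le\tfrac12\ell_Q^{-t}D_Q+c\,\ell_Q^{-t}(\Psi_Q+Z_Q)\qquad\text{for $Q'\in{\rm ch}_1(Q)$.}
\]
Iterate this inequality along the cubes which contain a given point of $Q^0$, and take the norm in $\ell^q$, or in $\ell^2$, with respect to the generation. Integration over $Q^0$ then gives
\begin{align}
\|D\|_{t,q}&\lesssim K+\|\Psi\|_{t,q}+\|Z\|_{t,q},\label{DB}\\
\|D\|_{*,q}&\lesssim K+\|\Psi\|_{*,q}+\|Z\|_{*,q}\qquad\text{if $t=1$.}\label{DW}
\end{align}
By \eqref{gamma}, $\Psi_Q\le\Phi_Q$ and $Z_Q\le N_Q$. Hence \eqref{Nbound}, \eqref{DB} and \eqref{osclower} yield $\|\sigma\|_{B^t_{q,q}(B_{1/4})}\lesssim K$. The same argument applies with the origin moved to any point of $\overline{B^0}$. By a finite covering,
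\begin{equation}\label{besov}
\|\sigma\|_{B^t_{q,q}(B^0)}\lesssim K .
\end{equation}
In particular, if $t\ne1$, then
\begin{equation}\label{sobolev}
\|\sigma\|_{W^{t,q}(B_{1/4})}\lesssim K .
\end{equation}

\medskip\noindent\textbf{Step 2:} \emph{the case $t=1$.}
We show that \eqref{sobolev} holds in this case as well. By \eqref{oscW}, $\|\Psi\|_{*,q}\lesssim K$. In view of \eqref{DW} and \eqref{osclower}, it suffices to prove that $\|Z\|_{*,q}\lesssim K$.

For $i\ge0$, let $\mathcal F_i$ be the family of cubes with $2^{-i-1}<e_Q\le2^{-i}$. On $Q$, the number $A_Q^\gamma$ is bounded by a multiple of the Hardy--Littlewood maximal function of $|\sigma|^\gamma\chi_{B_Q}$. Since $\gamma<2\le q$, the maximal operator is bounded on $L^{q/\gamma}(\ell^{2/\gamma})$ by the Fefferman--Stein theorem \cite{FeS71}. Hence
\[
\|A\chi_{\mathcal F_i}\|_{*,q}^q\lesssim\int|\sigma|^q\Big(\sum_{Q\in\mathcal F_i}\ell_Q^{-2}\chi_{B_Q}\Big)^{q/2}dx .
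\]
The balls of each generation have bounded overlap, and $\ell_Q^{-2}$ grows geometrically with the generation. At each point, the inner sum is therefore comparable with the supremum of its terms. Consequently,
\[
\|A\chi_{\mathcal F_i}\|_{*,q}^q\lesssim\sum_{Q\in\mathcal F_i}\ell_Q^{-q}\int_{B_Q}|\sigma|^qdx
\lesssim\sum_{Q\in\mathcal F_i}|Q|\,\ell_Q^{-q}\big(M_Q+\osc_q(\sigma,B_Q)\big)^q .
\]
The last step uses the equivalence of norms on affine functions. On $\mathcal F_i$ we have $M_Q\le2^{(i+1)m}N_Q$. The oscillations are controlled by \eqref{besov} and \eqref{oscB}. Together with \eqref{Nbound}, this gives $\|A\chi_{\mathcal F_i}\|_{*,q}\lesssim2^{im}K$. Since $m<2/\gamma$,
\[
\|Z\|_{*,q}\le\sum_{i\ge0}2^{-2i/\gamma}\|A\chi_{\mathcal F_i}\|_{*,q}\lesssim K .
\]

\medskip\noindent\textbf{Step 3:} \emph{the pressure.}
Consider the system \eqref{stokes}. Let $\widetilde\Pi=\Pi+x\cdot\dv P+b$, where the constant $b$ is chosen so that $\widetilde\Pi_{B_{1/4}}=0$. Then $\nabla\widetilde\Pi=\dv(\sigma-F+P)$. Hence $\|\widetilde\Pi\|_{L^{p'}(B_{1/4})}\lesssim K$ and
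\[
\Delta\widetilde\Pi=\dv\dv(\sigma-F+P).
\]
By \eqref{sobolev} and interior estimates for the Laplacian, $\|\widetilde\Pi\|_{W^{t,q}(B_{1/8})}\lesssim K$. The function $\Pi-\widetilde\Pi$ is a polynomial of degree less than $t$. Thus, for both systems,
\begin{equation}\label{unit}
[\sigma]_{W^{t,q}(B_{1/8})}+[\Pi]_{W^{t,q}(B_{1/8})}\lesssim K .
\end{equation}

\medskip\noindent\textbf{Step 4:} \emph{conclusion.}
By scaling and covering, \eqref{unit} implies that $\sigma,\Pi\in W^{t,q}_{\rm loc}(\Omega)$, and that
\begin{equation}\label{scaled}
[\sigma]_{W^{t,q}(B_r)}+[\Pi]_{W^{t,q}(B_r)}\lesssim[F]_{W^{t,q}(B_{3r/2})}+r^{\frac nq-\frac n{p'}-t}\|\sigma\|_{L^{p'}(B_{3r/2})}
\end{equation}
whenever $B_{2r}\subset\subset\Omega$. It remains to replace the norm in $L^{p'}$ with the norm in $L^1$. Let $R=1$ and
\[
\mathcal S=\sup\big\{r^{n/p}\|\sigma\|_{L^{p'}(B_r(x))}:\ B_{4r}(x)\subset B_2\big\}<\infty .
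\]
On balls, $W^{t,q}$ is compactly embedded into $L^{p'}$. By Ehrling's lemma and \eqref{scaled}, if $B_{4r}(x)\subset B_2$ and $\lambda\in(0,1)$, then
\[
r^{n/p}\|\sigma\|_{L^{p'}(B_r(x))}\le\lambda\,r^{n/p}\|\sigma\|_{L^{p'}(B_{2r}(x))}+c_\lambda\big([F]_{W^{t,q}(B_2)}+\|\sigma\|_{L^1(B_2)}\big).
\]
The ball $B_{2r}(x)$ is covered by $c(n)$ balls of radius $r/2$ which are admissible in the definition of $\mathcal S$. Choosing $\lambda$ small, we obtain $\mathcal S\lesssim[F]_{W^{t,q}(B_2)}+\|\sigma\|_{L^1(B_2)}$. Since $\|\sigma\|_{L^{p'}(B_{3/2})}\lesssim\mathcal S$, the inequality \eqref{scaled} yields \eqref{mainest} for $R=1$. The general case follows by scaling.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{C:L2} and \ref{C:sharp}]
Let $f\in L^q_{\rm loc}(\Omega)$ and let $B\subset\subset\Omega$ be a ball. The field $F=-\nabla\Delta^{-1}(f\chi_B)$ satisfies $f=-\dv F$ in $B$ and $\|\nabla F\|_{L^q(\R^n)}\lesssim\|f\|_{L^q(B)}$. Forces in $L^q$ are thus covered by the case $t=1$ of Theorem \ref{T:main}.

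For $t=1$ and $q=2$, the first condition in \eqref{range} amounts to $p>\frac{1+\sqrt5}2$. The lower bound in the second amounts to $p>\frac{2n}{n+2}$. The upper bound follows from the first condition if $p\le2$, and reads $\frac{n-1}{p'}<\frac n2$, that is $(n-2)(p-2)<2$, if $p\ge2$. This proves Corollary \ref{C:L2}, the estimate being obtained by letting $B$ decrease to $B_{2R}$.

If $p<2$ and $q=p'$, then $q>2$ and \eqref{range} reduces to $0<t<p-\frac1p$. This proves that the conditions in Corollary \ref{C:sharp} are sufficient. They are necessary by Example \ref{ex}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:NS}]
Locally, write $f=-\dv F_0$ with $F_0\in W^{1,2}$. Then $(u,\Pi)$ solves \eqref{stokes} with the datum $F=F_0+u\otimes u$. Suppose that $u\in W^{1,r}_{\rm loc}$ for some $r\in[p,\frac{12}5)$. Then $F\in W^{1,\rho}_{\rm loc}$, where $\rho=\frac{3r}{6-r}\in(1,2)$. Since $p>\frac95$, the Sobolev exponent $\rho^*=\frac{3r}{2(3-r)}$ lies in $(p',6)$. Define $q$ by $\frac12-\frac3q=-\frac3{\rho^*}$, so that
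\[
W^{1,\rho}_{\rm loc}\subset W^{1/2,q}_{\rm loc}\subset L^{\rho^*}_{\rm loc}.
\]
The pair $(t,q)=(\frac12,q)$ satisfies \eqref{range}, because $p'<\rho^*<6$ and the pair $(1,2)$ satisfies it. By Theorem \ref{T:main}, $\A(\E u)\in L^{\rho^*}_{\rm loc}$. By Korn's inequality, $u\in W^{1,(p-1)\rho^*}_{\rm loc}$, and
\[
\frac{(p-1)\rho^*}r\ge\frac{3(p-1)}{2(3-p)}>1 .
\]
After finitely many steps, $u\in W^{1,12/5}_{\rm loc}(\Omega)$. Then $\dv(u\otimes u)\in L^2_{\rm loc}(\Omega)$, and Corollary \ref{C:L2} applies.
\end{proof}

\end{document}
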